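\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{question}[subsection]{Question}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\lra}{\longrightarrow}
\newcommand{\xra}{\xrightarrow}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Hom}{\operatorname{Hom}}
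\newcommand{\pd}{\operatorname{pd}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\ul}{\underline}

\begin{document}

\title[Rigidity of Tor]{Rigidity of Tor for pairs of modules\\ of finite projective dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{13D07, 13D22, 13H10}
\keywords{finite projective dimension, Gorenstein ring, rigidity of Tor, tensor product, transversal ideals}

\begin{abstract}
We show that Tor need not be rigid when both modules have finite projective dimension. Over suitable Gorenstein isolated singularities, every finite pattern of vanishing occurs.
\end{abstract}

\maketitle

\section{Introduction}

Heitmann's counterexample \cite{He1} to the rigidity conjecture leaves the following case undecided:

\begin{question}
\label{qu:rigidity}
Let $R$ be a local ring, and let $M$ and $N$ be finitely generated $R$-modules, \emph{both} of finite projective dimension. If $\Tor^R_i(M,N)=0$ for some $i\ge1$, must $\Tor^R_j(M,N)=0$ for all $j\ge i$?
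\end{question}

We call a pair $(M,N)$ \emph{Tor-rigid} when this implication holds for it. Over a regular local ring every pair is Tor-rigid, by work of Auslander \cite{Au} and Lichtenbaum \cite{Li}. Lichtenbaum also proved rigidity over equicharacteristic hypersurfaces when $\pd_RM$ is finite. The rigidity conjecture, one of the homological conjectures studied by Peskine and Szpiro \cite{PS}, predicted that finiteness of $\pd_RM$ suffices over any local ring; see the surveys \cite{Ho,Ro}.

Heitmann disproved this with a module $M$ of projective dimension two over a generic ring, and a module $N$ of length three. His $N$ has infinite projective dimension, and just one Tor module vanishes before the last nonzero one. Serre's vanishing theorem raises a question parallel to \ref{qu:rigidity}, which KC \cite{KC} recently answered in the negative. We know of no earlier answer to Question \ref{qu:rigidity} itself.

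We show that rigidity fails for such pairs, that it fails already over simple elliptic singularities, and that no fixed number of consecutive vanishing Tor modules restores it. The next statement collects these results.

\begin{theorem}
\label{thm:main}
Let $k$ be an algebraically closed field. In each item below, $R$ is a Gorenstein normal local domain with an isolated singularity and residue field $k$. All the modules have finite projective dimension and are free on the punctured spectrum.
\begin{enumerate}[\quad\rm(1)]
\item
If $R$ is the local ring at the vertex of the cone over a smooth plane cubic, re-embedded by forms of degree $m\ge8$, then there are modules $M,N$ with
\[
\Tor^R_1(M,N)=0\qquad\text{and}\qquad\Tor^R_2(M,N)\cong k\,.
\]
\item
For each $p\ge2$ there are a ring $R$ of dimension $p$ and a module $N$ such that, given any nonnegative integers $n_1,\dots,n_p$, some module $M$ satisfies
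\[
\Tor^R_i(M,N)\cong k^{n_i}\qquad\text{for }1\le i\le p\,.
\]
\item
For each $a\ge1$ there are a ring $R$ and modules $U,V$ such that $U$, $V$ and $U\otimes_RV$ have depth at least $a$, and yet $\Tor^R_1(U,V)\ne0$.
\end{enumerate}
\end{theorem}

Part (1) is Theorem \ref{thm:elliptic}, part (2) is Corollary \ref{cor:patterns}, and part (3) is Theorem \ref{thm:torsion}. The dimensions in (1) and (2) are the least possible, since $\Tor^R_i(M,N)=0$ for $i>\dim R$.

The case of dimension two is related to an idea of Huneke, Iyengar and Wiegand \cite{HIW}. They study ideals without self-extensions in a one-dimensional Gorenstein ring. By duality and a count of lengths, they reduce the two-generated case to an equation $I\cap J=IJ$ between isomorphic ideals, that is, to the vanishing of a single Tor of two modules of finite length. They also limit such ideals by counting the generators of a product.

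Section \ref{sec:reductions} shows that the same vanishing, with no isomorphism required, decides Question \ref{qu:rigidity} for Gorenstein rings of dimension two. In Section \ref{sec:transversal} we count generators and solve $I\cap J=IJ$. Section \ref{sec:gaps} produces long gaps. There we borrow Heitmann's device of testing matrices with independent entries against a module of length three. The new point is to use a complex that is far from being a resolution, and to obtain acyclicity from tensor powers. Section \ref{sec:torsion} treats torsion in tensor products. Section \ref{sec:ci} concerns complete intersections, for which we do not settle the question.

\section{Reductions}
\label{sec:reductions}

All rings are commutative and noetherian, and all modules are finitely generated. Over a local ring $(R,\fm,k)$ we write $(-)^*$ for $\Hom_R(-,R)$ and $(-)^\vee$ for the Matlis dual. The least number of generators of $M$ is $\nu_R(M)$, and $\Omega^iM$ is its $i$th syzygy in a minimal free resolution.

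The two constructions that follow are standard. The first was used by Jothilingam \cite{Jot} to apply rigidity of Tor to Ext. The second is a hull of finite injective dimension, in the sense of Auslander and Buchweitz \cite{AB}.

\begin{subsection}{From finite length to finite projective dimension}
\label{ch:sharp}
Let $R$ be a Cohen-Macaulay local ring of dimension $p\ge1$. Let $L$ be a nonzero module of finite length, with minimal free resolution $G$, and set
\[
L^\sharp:=\coker(G_{p-1}^*\lra G_p^*)\,.
\]
Since $\Ext^i_R(L,R)=0$ for $i<p$, the sequence
\[
0\lra G_0^*\lra G_1^*\lra\cdots\lra G_p^*\lra L^\sharp\lra0
\]
is a minimal free resolution, so $\pd_RL^\sharp=p$. The complex $G$ is split exact at each nonmaximal prime, so $L^\sharp$ is free on the punctured spectrum. Tensoring the resolution with a module $N$ gives
\begin{equation}
\label{eq:sharp}
\Tor^R_{p-i}(L^\sharp,N)\cong\Ext^i_R(L,N)\qquad\text{for }0\le i<p\,.
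\end{equation}
\end{subsection}

\begin{lemma}
\label{lem:hull}
In the setting of \ref{ch:sharp}, suppose that $R$ is Gorenstein. If $\pd_RM$ is finite, then $\Tor^R_i(M,L^\sharp)\cong\Tor^R_i(M,L^\vee)$ for all $i\ge1$.
\end{lemma}

\begin{proof}
Here $\Ext^p_R(L,R)\cong L^\vee$, and $\Ext^i_R(L,R)=0$ for $i>p$. With $Z$ the image of $G_p^*\to G_{p+1}^*$, we therefore have exact sequences
\[
0\lra L^\vee\lra L^\sharp\lra Z\lra0
\quad\text{and}\quad
0\lra Z\lra G_{p+1}^*\lra G_{p+2}^*\lra\cdots\,.
\]
The second exhibits $Z$ as a syzygy of arbitrarily high order. As $\pd_RM$ is finite, it follows that $\Tor^R_i(M,Z)=0$ for $i\ge1$. Now apply $M\otimes_R-$ to the first sequence.
\end{proof}

\begin{proposition}
\label{prp:duality}
Let $R$ be a Gorenstein local ring of dimension $p\ge1$, and let $L,K$ be nonzero modules of finite length. Then
\[
\Tor^R_{p-i}(L^\sharp,K^\sharp)\cong\Tor^R_i(L,K)^\vee\qquad\text{for }0\le i<p\,.
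\]
\end{proposition}

\begin{proof}
Lemma \ref{lem:hull}, formula \eqref{eq:sharp} and Matlis duality give, in turn,
\[
\Tor^R_{p-i}(L^\sharp,K^\sharp)\cong\Tor^R_{p-i}(L^\sharp,K^\vee)\cong\Ext^i_R(L,K^\vee)\cong\Tor^R_i(L,K)^\vee\,.\qedhere
\]
\end{proof}

In dimension two this reduction loses nothing.

\begin{theorem}
\label{thm:criterion}
For a Gorenstein local ring $R$ of dimension two, these conditions are equivalent:
\begin{enumerate}[\quad\rm(1)]
\item $(M,N)$ is Tor-rigid whenever $\pd_RM$ is finite;
\item $(M,N)$ is Tor-rigid whenever $\pd_RM$ and $\pd_RN$ are finite;
\item $\Tor^R_1(L,K)\ne0$ for all nonzero modules $L,K$ of finite length.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (1) implies (2). If (3) fails for $L,K$, then Proposition \ref{prp:duality} yields $\Tor^R_1(L^\sharp,K^\sharp)=0$ and $\Tor^R_2(L^\sharp,K^\sharp)\cong(L\otimes_RK)^\vee\ne0$. Thus (2) implies (3).

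Suppose that (1) fails for $(M,N)$. Since $\pd_RM\le2$, we must have $\Tor^R_1(M,N)=0$ and $\Tor^R_2(M,N)\ne0$. Let $F$ be the minimal free resolution of $M$ and put
\[
L:=\coker(F_1^*\lra F_2^*)=\Ext^2_R(M,R)\,.
\]
At nonmaximal primes $M$ has projective dimension at most one, so $L$ has finite length. Also $\Hom_R(L,N)\cong\Tor^R_2(M,N)\ne0$. Hence $L$ is nonzero, and so is the largest submodule $N'\subseteq N$ of finite length.

The vanishing of $\Tor^R_1(M,N)$ says that each map $F_1^*\to N$ that kills the image of $F_0^*$ factors through $F_2^*$. This applies in particular to maps that kill the kernel of $F_1^*\to F_2^*$, so $\Ext^1_R(L,N)=0$. As $\Hom_R(L,N/N')=0$, we get $\Ext^1_R(L,N')=0$. Dualizing gives $\Tor^R_1(L,(N')^\vee)=0$, and so (3) fails.
\end{proof}

\section{Transversal ideals}
\label{sec:transversal}

Ideals $I$ and $J$ are \emph{transversal} if $I\cap J=IJ$; equivalently, $\Tor^R_1(R/I,R/J)=0$. We look for a transversal pair with $IJ=\fm^2$. Such a pair has to satisfy
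\[
\nu_R(I)+\nu_R(J)\le\nu_R(\fm)\qquad\text{and}\qquad\nu_R(I)\,\nu_R(J)\ge\nu_R(\fm^2)\,.
\]
High Veronese subrings leave ample room for both inequalities. In this section $k$ is a field, and graded algebras are generated over $k$ in degree one.

\begin{lemma}
\label{lem:transversal}
Let $A$ be a graded algebra, and suppose that $A_1=X\oplus Y$ and $XY=A_2$. The ideals $I=XA$ and $J=YA$ then satisfy
\[
I\cap J=IJ=A_{\ge2}\qquad\text{and}\qquad I+J=A_{\ge1}\,.
\]
\end{lemma}

\begin{proof}
The ideal $IJ$ is generated by $A_2$, so it equals $A_{\ge2}$. Since $X\cap Y=0$, the ideal $I\cap J$ has no nonzero element of degree less than two. Thus $I\cap J\subseteq IJ\subseteq I\cap J$. The last equality is clear.
\end{proof}

\begin{lemma}
\label{lem:binary}
Let $P=k[s,t]$ and $m\ge8$. Let $X\subseteq P_m$ be the span of $s^m$, $s^{m-1}t$, $st^{m-1}$ and $t^m$.
\begin{enumerate}[\quad\rm(1)]
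\item There is a subspace $Y_0$ with $P_m=X\oplus Y_0$ and $XY_0=P_{2m}$.
\item One has $XP_{m-e}=P_{2m-e}$ for $e=1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We set $s=1$, and write $[a,b]$ for an interval of integers.

(1) Put $\Sigma=\{2,4\}\cup[6,m-2]$. Let $Y_0$ be spanned by the $t^j$ with $j\in\Sigma$, together with
\[
g=1+t^3\qquad\text{and}\qquad h=t^5+t^m\,.
\]
Then $X+Y_0$ contains every $t^j$ with $j\in[0,m]$, and $\dim Y_0\le m-3$. Hence $P_m=X\oplus Y_0$.

We have $\Sigma\cup(\Sigma+1)=[2,m-1]$, so $XY_0$ contains $t^j$ for each $j$ in
\[
\Sigma+\{0,1,m-1,m\}=[2,m-1]\cup[m+1,2m-2]\,.
\]
Modulo these monomials, the products $g$, $tg$, $t^mg$, $t^{m-1}h$, $t^mh$ are $1$, $t$, $t^m$, $t^{2m-1}$, $t^{2m}$, respectively. These are all the remaining monomials.

(2) The exponents that occur in $XP_{m-e}$ form the set $[0,m-e+1]\cup[m-1,2m-e]$, which is $[0,2m-e]$.
\end{proof}

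We write $S^{(m)}=\bigoplus_jS_{jm}$ for the $m$th Veronese subring of a graded algebra $S$. If $S$ is Gorenstein with canonical module $S(a)$, and $m$ divides $a$, then $S^{(m)}$ is Gorenstein; see \cite[Chapter 3]{GW}.

\begin{theorem}
\label{thm:elliptic}
Let $S$ be the homogeneous coordinate ring of a smooth plane cubic over an algebraically closed field $k$. Let $m\ge8$, and let $R$ be the localization of $S^{(m)}$ at its homogeneous maximal ideal. There are $R$-modules $M,N$ of projective dimension two, free on the punctured spectrum, with
\[
\Tor^R_1(M,N)=0\qquad\text{and}\qquad\Tor^R_2(M,N)\cong k\,.
\]
\end{theorem}

\begin{proof}
The canonical module of $S$ is $S$ itself, so $A=S^{(m)}$ is Gorenstein of dimension two. As $\Proj A$ is smooth, $R$ has an isolated singularity; in particular it is a normal domain.

Choose coordinates $s,t,z$ in which the cubic is monic in $z$. With $P=k[s,t]$ we then have $S=P\oplus Pz\oplus Pz^2$. Take $X$ and $Y_0$ from Lemma \ref{lem:binary}, and set
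\[
Y=Y_0\oplus P_{m-1}z\oplus P_{m-2}z^2\,.
\]
That lemma gives $A_1=X\oplus Y$ and
\[
XY=P_{2m}\oplus P_{2m-1}z\oplus P_{2m-2}z^2=A_2\,.
\]
By Lemma \ref{lem:transversal}, the modules $L=R/XR$ and $K=R/YR$ have finite length and satisfy $\Tor^R_1(L,K)=0$ and $L\otimes_RK\cong k$. Apply Proposition \ref{prp:duality}, and take $M=L^\sharp$ and $N=K^\sharp$.
\end{proof}

\begin{example}
Let $R$ be the local ring at the vertex of $k[s,t]^{(m)}$, with $m\ge8$. Over $\mathbb C$ this is a cyclic quotient singularity. Put $L=R/XR$ and $K=R/Y_0R$. By the two lemmas and \eqref{eq:sharp}, one has $\Tor^R_1(L^\sharp,K^\vee)=0$ and $\Tor^R_2(L^\sharp,K^\vee)\cong k$. So the original conjecture, with only one module of finite projective dimension, fails for rational surface singularities.
\end{example}

\begin{remark}
Condition (3) of Theorem \ref{thm:criterion} depends only on the completion of $R$. By \cite{He2}, a complete local ring of depth at least two that contains $\mathbb Q$ is the completion of a local unique factorization domain. Therefore Question \ref{qu:rigidity} also has a negative answer for some two-dimensional Gorenstein unique factorization domains.
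\end{remark}

\section{Long gaps}
\label{sec:gaps}

Fix an algebraically closed field $k$ and an integer $p\ge2$. Our aim is to make $\Tor_1,\dots,\Tor_{p-1}$ vanish while $\Tor_p$ does not. We begin with a complex that has the required behavior against one small module, but is not acyclic.

\begin{subsection}{A complex of matrices of rank one}
\label{ch:seed}
Let $S$ be a polynomial ring over $k$ in $n=2^{p+1}$ variables. Name all but one of the variables
\[
y_{i,a}\qquad\text{for }0\le i\le p\text{ and }1\le a\le2^i\,,
\]
and set $B=S^{(2)}$. Since $n$ is even, $B$ is a Gorenstein domain of dimension $n$. It is the cone over a Veronese variety, so it is smooth away from the vertex.

Let $u_i$ be the column with entries $y_{i,1},\dots,y_{i,2^i}$. Define rows $v_0=(y_{0,1})$ and
\[
v_i=(y_{i,2},\,-y_{i,1},\,y_{i,4},\,-y_{i,3},\,\dots,\,y_{i,2^i},\,-y_{i,2^i-1})\qquad\text{for }i\ge1\,.
\]
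Thus $v_iu_i=0$ for $i\ge1$. The matrices $\partial^i=u_{i+1}v_i$ have entries in $B_1$ and define a complex
\[
G:\qquad 0\lra B\xra{\ \partial^0\ }B^2\xra{\ \partial^1\ }B^4\lra\cdots\xra{\ \partial^{p-1}\ }B^{2^p}\lra0
\]
in cohomological degrees $0,\dots,p$.
\end{subsection}

\begin{lemma}
\label{lem:seed}
There is a graded $B$-module $E=E_0\oplus E_1$ of length three such that
\[
\HH^0(G\otimes_BE)\cong k\qquad\text{and}\qquad\HH^i(G\otimes_BE)=0\quad\text{for }0<i<p\,.
\]
\end{lemma}

\begin{proof}
Put $E_0=k^2$ and $E_1=k$. Any linear map $\rho\colon B_1\to\Hom_k(E_0,E_1)$ makes $E$ a graded $B$-module, with $B_{\ge2}$ acting as zero.

Up to sign, the entries of $\partial^i$ are the monomials $y_{i+1,a}y_{i,b}$, each occurring once. So the entries of all the $\partial^i$ together are linearly independent, and we may prescribe $\rho$ on them at will. Send the $(a,b)$ entry of $\partial^i$ to the first coordinate function on $E_0$ if $a=2b-1$, to the second if $a=2b$, and to zero otherwise.

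With this choice $\partial^i\otimes E$ maps $E_0^{2^i}$ isomorphically onto $E_1^{2^{i+1}}$, and it kills $E_1^{2^i}$. Its kernel is therefore $E_1^{2^i}$. For $0<i<p$ this is the image of $\partial^{i-1}\otimes E$, and for $i=0$ it is $k$.
\end{proof}

Two classical results enter the next proof. The first is Bertini's theorem, valid in any characteristic: a general hyperplane section of a smooth locally closed subscheme of projective space over $k$ is smooth \cite[Corollaire 6.11]{Jou}. The second is the acyclicity lemma \cite[Lemme I.1.8]{PS}: if $0\to F_p\to\cdots\to F_0\to0$ is a complex of finite free modules over a local ring of depth at least $p$, and $\HH_i(F)$ has finite length for all $i\ge1$, then $\HH_i(F)=0$ for all $i\ge1$.

\begin{theorem}
\label{thm:gap}
There is a Gorenstein normal local domain $R$ of dimension $p$, with an isolated singularity and residue field $k$, that has modules $M,N$ with the following properties. Both have projective dimension $p$ and are free on the punctured spectrum, and
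\[
\Tor^R_i(M,N)=0\quad\text{for }0<i<p\,,\qquad\text{while}\qquad\Tor^R_p(M,N)\cong k\,.
\]
\end{theorem}

\begin{proof}
Set $q=2p-1$ and form the tensor powers over $k$
\[
T=B^{\otimes q}\,,\qquad C=G^{\otimes q}\,,\qquad K=E^{\otimes q}\,.
\]
Then $T$ is a graded Gorenstein domain of dimension $D=qn$, and $C$ is a complex of finite free $T$-modules whose differentials have entries in $T_1$. The $T$-module $K$ lives in degrees $0,\dots,q$. Since $C\otimes_TK\cong(G\otimes_BE)^{\otimes q}$, Lemma \ref{lem:seed} and the K\"unneth formula give
\begin{equation}
\label{eq:kunneth}
\HH^0(C\otimes_TK)\cong k\qquad\text{and}\qquad\HH^j(C\otimes_TK)=0\quad\text{for }0<j<p\,.
\end{equation}

\medskip

\emph{The ring.} Let $w_\ell\in T$ be the copy, in the $\ell$th factor, of the entry $y_{1,1}y_{0,1}$ of $\partial^0$. Let $W\subseteq\Spec T$ be the locus where at least $p$ of the elements $w_1,\dots,w_q$ vanish. These elements come from distinct factors, so $W$ has codimension $p$. At a singular point of $\Spec T$ one of the $q$ components is the vertex of $\Spec B$, so the singular locus has codimension at least $n\ge p$. The union of the two loci thus defines a closed subset $Z\subseteq\Proj T$ of dimension at most $D-p-1$.

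Choose general forms $f_1,\dots,f_{D-p}\in T_{q+1}$. Their common zero locus in $\Proj T$ misses $Z$. It is smooth of dimension $p-1$, by Bertini's theorem applied to the embedding given by $T_{q+1}$. In particular the $f_i$ form a regular sequence.

Let $R$ be the localization of $T/(f_1,\dots,f_{D-p})$ at its homogeneous maximal ideal. It is Gorenstein of dimension $p$ and regular on the punctured spectrum. As $p\ge2$, Serre's criterion shows that it is a normal domain. The $f_i$ annihilate $K$ for reasons of degree, so $K$ is an $R$-module of finite length.

\medskip

\emph{The module $M$.} Let $F$ be the complex of free $R$-modules with $F_i=C^{p-i}\otimes_TR$ for $0\le i\le p$, and zero elsewhere. Put $M=\HH_0(F)$.

Let $\fp$ be a nonmaximal prime of $R$, with residue field $\kappa$. Its image in $\Spec T$ lies outside $W$, so at least $q-(p-1)=p$ of the $w_\ell$ are nonzero in $\kappa$. The complex $C\otimes_T\kappa$ is a tensor product over $\kappa$ of $q$ specializations of $G$, and those with $w_\ell\ne0$ have no cohomology in degree zero. By the K\"unneth formula, $\HH^j(C\otimes_T\kappa)=0$ for $j<p$. In other words, $\HH_i(F\otimes_R\kappa)=0$ for $i\ge1$.

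Over $R_\fp$, the complex $F_\fp$ is the direct sum of a split exact complex and a minimal one. By what was just shown, the minimal summand is concentrated in degree zero. Hence $M_\fp$ is free and $\HH_i(F)_\fp=0$ for $i\ge1$.

The acyclicity lemma now shows that $F$ is a free resolution of $M$. It is minimal and $F_p=R$, so $\pd_RM=p$. Moreover
\[
\Tor^R_i(M,K)\cong\HH^{p-i}(C\otimes_TK)\qquad\text{for }1\le i\le p\,.
\]

\medskip

\emph{The module $N$.} Set $N=(K^\vee)^\sharp$. By \ref{ch:sharp}, it has projective dimension $p$ and is free on the punctured spectrum. Lemma \ref{lem:hull} gives $\Tor^R_i(M,N)\cong\Tor^R_i(M,K)$ for $i\ge1$, and \eqref{eq:kunneth} finishes the proof.
\end{proof}

\begin{corollary}
\label{cor:patterns}
Let $R$ and $N$ be as in Theorem \ref{thm:gap}, and let $n_1,\dots,n_p$ be nonnegative integers. There is a module $M'$ of finite projective dimension, free on the punctured spectrum, such that $\Tor^R_i(M',N)\cong k^{n_i}$ for $1\le i\le p$.
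\end{corollary}

\begin{proof}
Let $M$ be the module in the theorem. For $i\ge1$ and $1\le j\le p$ we have
\[
\Tor^R_i(\Omega^{p-j}M,N)\cong\Tor^R_{p+i-j}(M,N)\,.
\]
This is $k$ when $i=j$, and zero otherwise. Take $M'=R\oplus\bigoplus_{j=1}^p(\Omega^{p-j}M)^{n_j}$.
\end{proof}

\section{Connection with torsion in tensor products}
\label{sec:torsion}

Over a regular local ring, if $U\otimes_RV$ is nonzero and torsionfree, then $\Tor^R_i(U,V)=0$ for all $i\ge1$; see \cite{Au,Li}. Huneke and Wiegand \cite{HW} reach the same conclusion over a hypersurface domain when $U\otimes_RV$ is reflexive. One might hope that, over other rings, it would be enough for both modules to have finite projective dimension and for the depths to be large. This is not so.

\begin{theorem}
\label{thm:torsion}
Let $a\ge1$, and let $R$ be the ring of Theorem \ref{thm:gap} for $p=2a+1$. There are modules $U,V$ of finite projective dimension, free on the punctured spectrum, with
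\[
\depth U=\depth V=a\,,\qquad\depth(U\otimes_RV)\ge a\,,\qquad\Tor^R_1(U,V)\cong k\,.
\]
\end{theorem}

\begin{proof}
With $M,N$ as in Theorem \ref{thm:gap}, set $U=\Omega^aM$ and $V=\Omega^aN$. Both have projective dimension $p-a$, and hence depth $a$. Also
\[
\Tor^R_1(U,V)\cong\Tor^R_{2a+1}(M,N)\cong k\,.
\]
For $1\le i\le a$ we have $\Tor^R_i(M,V)\cong\Tor^R_{i+a}(M,N)=0$. Writing $F$ for the minimal free resolution of $M$, we obtain an exact sequence
\[
0\lra U\otimes_RV\lra F_{a-1}\otimes_RV\lra\cdots\lra F_0\otimes_RV\lra M\otimes_RV\lra0\,.
\]
Each $F_i\otimes_RV$ has depth $a$, so the depth lemma yields $\depth(U\otimes_RV)\ge a$.
\end{proof}

\begin{remark}
The three modules $U$, $V$ and $U\otimes_RV$ are torsionfree, and they are reflexive once $a\ge2$. They violate Auslander's depth formula, because
\[
\depth U+\depth V=2a<3a+1\le\depth R+\depth(U\otimes_RV)\,.
\]
\end{remark}

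\section{Complete intersections}
\label{sec:ci}

We have not decided Question \ref{qu:rigidity} for complete intersections, nor for pairs of modules that also have finite length. We close with two observations on the first of these problems. To begin with, the method of Section \ref{sec:transversal} cannot reach complete intersections.

\begin{proposition}
\label{prp:not-ci}
Let $(Q,\fn)$ be a regular local ring, and let $R=Q/\fc$, with maximal ideal $\fm$. If $R$ has transversal $\fm$-primary ideals $I,J$ with $I+J=\fm$, then $\nu_Q(\fc)\ge\dim Q$. In particular, a complete intersection of positive dimension has no such ideals.
\end{proposition}

\begin{proof}
Let $X,Y\subseteq Q$ be the inverse images of $I,J$. Then $X+Y=\fn$ and $X\cap Y=XY+\fc$. Choose a regular system of parameters $\ul x,\ul y$ of $Q$ with $\ul x$ in $X$ and $\ul y$ in $Y$. Let $\fa$ be the image of $X$ in $Q/(\ul x)$, and $\fb$ the image of $Y$ in $Q/(\ul y)$. Both ideals have finite colength, so Krull's height theorem gives $\nu(\fa)+\nu(\fb)\ge\dim Q$.

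Consider the natural map
\[
X\cap Y\lra\fa/\fn\fa\oplus\fb/\fn\fb\,.
\]
Since $X=(\ul x)+(X\cap(\ul y))$, the submodule $X\cap(\ul y)$ maps onto the first summand and to zero in the second. By symmetry, the map is surjective. It kills $XY$, so its restriction to $\fc$ is still surjective. Hence $\nu_Q(\fc)\ge\nu(\fa)+\nu(\fb)$.

For the last assertion, complete the ring and present it as a quotient by a regular sequence. That sequence has fewer than $\dim Q$ elements.
\end{proof}

On the other hand, a positive answer for complete intersections would bear on the Huneke--Wiegand conjecture. For a one-dimensional Gorenstein domain $B$, that conjecture predicts that an ideal $\fa$ with $\Ext^1_B(\fa,\fa)=0$ is principal. It was recently disproved \cite{Ph,CGI}; none of our examples depends on this.

\begin{proposition}
\label{prp:HW}
Let $B$ be a one-dimensional Gorenstein local ring, essentially of finite type over its residue field $k$. Let $a,b$ be regular elements such that $\fa=(a,b)$ is not principal and $\Ext^1_B(\fa,\fa)=0$. Let $R$ be the localization of $B\otimes_kB$ at the kernel of $B\otimes_kB\to k$. Then Question \ref{qu:rigidity} has a negative answer for $R$. If $B$ is a complete intersection, so is $R$.
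\end{proposition}

\begin{proof}
The map $B\to R$ is flat with closed fiber $B$. Thus $R$ is Gorenstein of dimension two, and it is a complete intersection when $B$ is one.

The ideals $I=((a):b)$ and $J=((b):a)$ are proper and have finite colength. According to \cite[Corollary 5.7]{HIW}, the condition $\Ext^1_B(\fa,\fa)=0$ is equivalent to $I\cap J=IJ$. Hence $\Tor^B_1(B/I,B/J)=0$. By the K\"unneth formula, the $R$-modules $L=B/I\otimes_kB/I$ and $K=B/J\otimes_kB/J$ satisfy $\Tor^R_1(L,K)=0$. They are nonzero and have finite length, so Theorem \ref{thm:criterion} applies.
\end{proof}

\end{document}
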